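\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\oP}{\overline{\mathbf{P}}}
\newcommand{\oE}{\overline{\mathbf{E}}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ii}{\mathrm{i}}
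\newcommand{\rad}{\operatorname{rad}}
\newcommand{\cgr}{c_{\mathrm{gr}}}
\newcommand{\cres}{c_{\mathrm{res}}}
\newcommand{\dG}{d_{\mathrm{GHP}}}
\newcommand{\BISE}{B^{\mathrm{ISE}}}
\newcommand{\BhISE}{B^{h\text{-}\mathrm{ISE}}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\par\smallskip}

\title[Random walk on uniform lattice trees and animals]{Scaling limit for the random walk on uniform lattice trees and lattice animals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple random walk on a uniformly chosen lattice tree or lattice animal with exactly $n$ edges converges, after rescaling, to the Brownian motion on the integrated super-Brownian excursion. This holds for nearest-neighbour trees in dimension $d\geq16$, for nearest-neighbour animals in dimension $d\geq17$, and for both sufficiently spread-out models in dimension $d>8$. The proof goes through a general theorem whose only hypothesis is the square condition. It also shows that the graph converges to the continuum random tree with its Brownian embedding, and that the number of $n$-edge animals is asymptotic to $Cn^{-5/2}z_c^{-n}$.
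\end{abstract}

\maketitle

\section{Introduction}

De Gennes' problem of the ant in the labyrinth \cite{dG} asks how a random walk moves on a large critical random graph. In high dimension the exponents are those of a critical branching random walk, as Kozma and Nachmias \cite{KN} proved for the spectral dimension of percolation. The scaling limit is expected to be the Brownian motion on the integrated super-Brownian excursion (BISE), constructed by Croydon \cite{Cr09}. For percolation this has recently been proved by Cabezas, Croydon and Fribergh \cite{CCF}, building on the scaling limit of the cluster due to Blanc-Renaudie and Hutchcroft \cite{BH}. There the cluster is conditioned to have a large height, or a volume in a macroscopic range.

The work closest to ours is that of Ben Arous, Cabezas and Fribergh \cite{BCF}. Using their criterion \cite{BCFa} and the lace expansion results of \cite{CFHP2,CFHP}, they proved convergence to the BISE for critical lattice trees in dimension $d>8$, provided that the lattice is sufficiently spread out and that the tree is conditioned on its height. They point out \cite[Section 5.2]{BCF} that their geometric hypothesis has not been verified under a conditioning on the exact volume for any model other than branching random walk. For lattice trees that conditioning is the uniform measure. Super-Brownian limits for lattice animals, and for nearest-neighbour trees in explicit dimensions, are raised as problems in \cite[Section 1.4]{FH}.

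In this article we treat the uniform measure, the nearest-neighbour lattice and lattice animals together. We first state the result for these models, and then describe the general theorem behind it.

\subsection{Uniform lattice trees and lattice animals}

Let $d\geq2$. Two points of $\Z^d$ are adjacent if their difference lies in $\cN$, which is either $\{e:\|e\|_1=1\}$ (the \emph{nearest-neighbour} lattice) or $\{e:0<\|e\|_\infty\leq L\}$ (the \emph{spread-out} lattice). A lattice animal is a finite connected subgraph, possibly a single vertex. A lattice tree is an animal without cycles. We fix one of the two classes and call its members \emph{polymers}. A polymer is \emph{rooted} if it contains the origin $o$.

Write $|A|$ for the number of edges of $A$, and $t_n$ for the number of polymers with $n$ edges up to translation. The limit $1/z_c=\lim t_n^{1/n}$ exists in $(0,\infty)$; see \cite{Ma}. Let $\bP_n$ be the uniform law on rooted polymers with $n$ edges. Let $\bP$ be the critical law, which gives to each rooted polymer a probability proportional to $z_c^{|A|}$; it is well defined in all the cases below. The height $H(A)$ is the largest graph distance in $A$ from $o$. Finally, $(X^A_t)_{t\geq0}$ is the discrete-time simple random walk on $A$, started at $o$ and linearly interpolated.

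\begin{theorem}\label{main}
Consider one of the following models:
\begin{itemize}
\item nearest-neighbour lattice trees with $d\geq16$;
\item nearest-neighbour lattice animals with $d\geq17$;
\item spread-out lattice trees or lattice animals with $d>8$ and $L\geq L_0(d)$.
\end{itemize}
There are constants $C_0,\dots,C_4\in(0,\infty)$ such that, as $n\to\infty$:
\begin{enumerate}
\item under $\bP_n$,
\[
\bigl(n^{-1/4}X^{A}_{n^{3/2}t}\bigr)_{t\geq0}\to\bigl(C_1\BISE_{C_2t}\bigr)_{t\geq0};
\]
\item for each $h>0$, under $\bP[\,\cdot\mid H(A)\geq hn]$,
\[
\bigl(n^{-1/2}X^{A}_{n^{3}t}\bigr)_{t\geq0}\to\bigl(C_3\BhISE_{C_4t}\bigr)_{t\geq0};
\]
\item $t_n\sim C_0\,n^{-5/2}z_c^{-n}$.
\end{enumerate}
The limits in (1) and (2) are in annealed law, for locally uniform convergence. The limiting processes are defined in Section~\ref{s:bise}.
\end{theorem}

The main theorem of \cite{BCF} is part (2) for spread-out trees. We do not use it. For uniform trees, on the spread-out lattice or in sufficiently large dimension, Derbez and Slade \cite{DS} proved that the empirical measure converges to the integrated super-Brownian excursion, and Hara and Slade \cite{HS92} proved (3). For animals, as far as we know, the exponent in (3) had only been identified through up-to-constants bounds on generating functions \cite{HS90,FH}; see the discussion in \cite[Section 1]{LS}.

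\subsection{A single condition for the convergence towards the BISE}

Our general hypothesis is the \emph{square condition}, which says that the fourfold convolution of the critical two-point function is finite at the origin. It is the usual criterion for mean-field behaviour of the susceptibility \cite{BFG,TH,HS90}. We show that it implies the asymptotic formula for $t_n$ and the joint scaling limit of the polymer and of the walk, with space normalized by the radius of gyration (Theorems~\ref{thm:count} and~\ref{thm:limit}). No small parameter is needed. The lace expansion enters only through published results on the two-point function.

The proof has three parts.
\begin{itemize}
\item Local limits of large polymers satisfy a linear equation. An ergodic argument shows that it has only one admissible solution. Hence the probability that three large polymers can be glued together has a limit.
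\item This gives an approximate differential equation for the generating function. A stability argument controls it around the whole circle of convergence, and we deduce asymptotics at every size.
\item A uniform polymer therefore splits into three asymptotically independent uniform polymers with Dirichlet sizes. This recursion gives tightness and identifies the limit.
\end{itemize}

Several ingredients come from earlier work. The inequalities of Section~\ref{s:split} are the skeleton inequalities of \cite{BFG,TH,HS90}. Lemma~\ref{lem:add} adapts Kesten's ratio argument \cite{Ke,Ma}, and Proposition~\ref{prop:unique} uses Hopf's classical comparison of forward and backward averages. Vertex factors built from incipient infinite clusters appear for percolation in \cite{BH,CCHS}, and approximate differential equations for moments are central to Hutchcroft's work on long-range percolation \cite{Hu}. The recursion for the continuum random tree is due to Aldous \cite{Al94}. Albenque and Goldschmidt \cite{AG} showed that it characterizes that tree, and Proposition~\ref{prop:fdd} is an approximate and spatial version of their result.

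Two questions are left open. We do not prove the square condition for the nearest-neighbour models in the remaining dimensions above $8$. Also, the square condition alone gives us a radius of gyration equal to $n^{1/4}$ times a slowly varying factor. To show that this factor converges we use the asymptotics of the two-point function, which are known for all the models of Theorem~\ref{main}.

\subsection{Organization of the paper}

Section~\ref{s:bise} introduces the limiting objects, and Section~\ref{s:dec} the decompositions of a polymer. The general theorems are stated in Section~\ref{s:thms}. Sections~\ref{s:local}, \ref{s:count} and~\ref{s:limit} contain the three parts of the proof. Theorem~\ref{main} is deduced in Section~\ref{s:app}.

\subsection{Notations}

We write $d_A$ for the graph distance in $A$, and $R_A\leq d_A$ for the effective resistance with unit conductances. If $|A|\geq1$, then $m_A$ is the probability measure $m_A(x)=\deg_A(x)/(2|A|)$, and $V_1,V_2,\dots$ are independent samples from $m_A$. Convolution, on $\Z^d$ or on $\{0,1,2,\dots\}$, is denoted by $*$. For a measure $\nu$, $\nu[F;E]$ is the integral of $F$ over $E$. The letters $c,C$ stand for positive finite constants that may depend on the model and vary between occurrences.

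\section{Brownian motion on the ISE}\label{s:bise}

\subsection{The continuum random tree and its embedding}

Let $\mathbf e$ be a normalized Brownian excursion. The continuum random tree $(\fT,d_\fT)$ is the quotient of $[0,1]$ by the pseudo-metric $\mathbf e(s)+\mathbf e(t)-2\min_{[s,t]}\mathbf e$. Its root $\varrho$ is the class of $0$, and $\lambda_\fT$ is the image of Lebesgue measure. The tree is compact and $\lambda_\fT$ has full support. We use two results of Aldous \cite{Al91,Al94}; see also \cite{AG}.
\begin{itemize}
\item[(A1)] The law of $(\fT,d_\fT,\lambda_\fT,\varrho)$ is unchanged if $\varrho$ is replaced by a sample from $\lambda_\fT$. In particular the mean distance between two samples is $\mathfrak m=\E\int_0^1\mathbf e=\sqrt{\pi/8}$.
\item[(A2)] Let $\Delta=(\Delta_1,\Delta_2,\Delta_3)$ have the Dirichlet$(\frac12,\frac12,\frac12)$ law. Take three independent copies of $\fT$, multiply the distances of the $i$-th copy by $\Delta_i^{1/2}$ and its measure by $\Delta_i$, sample one point in each copy, and identify these three points. The resulting measured metric space has the law of $(\fT,d_\fT,\lambda_\fT)$.
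\end{itemize}

Given $\fT$, let $\phi:\fT\to\R^d$ be the continuous centred Gaussian field such that $\phi(\varrho)=0$ and $\phi(x)-\phi(y)$ has covariance $d_\fT(x,y)\mathrm{Id}$, with independent coordinates. The ISE is the measure $\lambda_\fT\circ\phi^{-1}$. Let $\mathcal E$ be the resistance form of $(\fT,d_\fT)$. The process $\BISE$ is the image under $\phi$ of the diffusion associated with $\frac12\mathcal E$ on $L^2(\lambda_\fT)$, started at $\varrho$; see \cite{Cr09}. The process $\BhISE$ is defined in the same way from an It\^o excursion conditioned to reach the level $h$, with Lebesgue measure left unnormalized. These are the conventions of \cite{BCF}.

\subsection{From the graph to the walk}

A \emph{spatial space} is a compact set equipped with two metrics that induce its topology, a probability measure of full support, a root and a continuous map to $\R^d$. The distance $\dG$ between two spatial spaces is the infimum of those $\epsilon$ for which there is a closed correspondence with the following properties: it contains the pair of roots; it distorts each of the two metrics by at most $\epsilon$; corresponding points have images at distance at most $\epsilon$; and some coupling of the two measures gives it mass at least $1-\epsilon$. We put $\fX=(\fT,d_\fT,d_\fT,\lambda_\fT,\varrho,\phi)$.

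\begin{proposition}[Croydon]\label{prop:croydon}
Let $A_n$ be deterministic rooted polymers with $|A_n|=n$, and let $\alpha_n,\alpha_n',\sigma_n\to\infty$. Suppose that
\[
\bigl(A_n,\ d_{A_n}/\alpha_n',\ R_{A_n}/\alpha_n,\ m_{A_n},\ o,\ x\mapsto x/\sigma_n\bigr)
\]
converges in $\dG$ to a realization of $\fX$. Then $(\sigma_n^{-1}X^{A_n}_{n\alpha_nt})_{t\geq0}$ converges in law to $\BISE$ on that realization.
\end{proposition}

This is the compact case of \cite[Theorem 7.1]{Cr18}. That theorem shows that the walk with mean-one exponential holding times, observed at time $2n\alpha_nt$, converges to the embedded process associated with $\mathcal E$, which is $\BISE_{2t}$. The law of large numbers removes the holding times.

\section{Decompositions of a polymer}\label{s:dec}

The \emph{weight} of a polymer is $w(A)=z_c^{|A|}$. Set
\[
G_n(x)=\sum_{A\ni o,x:\ |A|=n}w(A),\qquad a_n=G_n(o),\qquad b_n=(n+1)a_n,\qquad \tau_n=t_nz_c^n,
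\]
and $B(u)=\sum_{n\geq0}b_ne^{-nu}$ for $\operatorname{Re}u>0$. Note that $b_0=1$. A polymer with $n$ edges has between $c(n+1)$ and $n+1$ vertices. Hence $\sum_xG_n(x)\leq b_n$, and $b_n\asymp n^2\tau_n$ for $n\geq1$.

Let $\oP_n$ be the uniform law on translation classes of polymers with $n$ edges. The law of the class under $\bP_n$ has a density with respect to $\oP_n$ that lies in $[c,C]$. Counting pairs made of a class and an oriented edge gives, for any function $F$ of rooted polymers,
\begin{equation}\label{eq:root}
2n\tau_n\,\oE_n[F(A-V_1)]=a_n\,\bE_n[\deg_A(o)F(A)].
\end{equation}

\subsection{Splitting a polymer in three}\label{s:split}

Suppose that $P_1,\dots,P_k$ are edge-disjoint connected subgraphs of a polymer $A$. Then $A$ is the union of edge-disjoint polymers $A_i\supset P_i$. Indeed, as long as some edge is unassigned, one of the unassigned edges touches a piece and can be added to it. We have $w(A)=\prod_iw(A_i)$.

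Let $A$ be rooted and let $x,y\in A$. In a spanning tree of $A$ there are edge-disjoint paths from some vertex $u$ to $o$, $x$ and $y$. Extending them gives edge-disjoint polymers $A_1\ni o$, $A_2\ni x$ and $A_3\ni y$, which all contain $u$ and have union $A$. We fix one such choice and call it the \emph{splitting} of $(A,x,y)$. Each piece is regarded as rooted at $u$ and carries one marked vertex. The three marked pieces determine $(A,x,y)$, so
\begin{equation}\label{eq:skeleton}
(n+1)b_n\leq C\,(b*b*b)_n.
\end{equation}

A standard consequence is that $B(t)\to\infty$ as $t\downarrow0$. To see this, note that $B_N(t)=\sum_{n\leq N}b_ne^{-nt}$ satisfies $-B_N'\leq CB_N^3$ on $\R$. Thus $B_N(0)^{-2}\leq B_N(-t)^{-2}+2Ct$ for $t>0$. Let $N\to\infty$, using $b_n^{1/n}\to1$, and then let $t\downarrow0$.

\subsection{Junctions}

A \emph{bridge} of $A$ is an edge whose removal disconnects $A$. The \emph{blocks} of $A$ are the components left after removing all bridges. Blocks and bridges form a tree. Two distinct vertices lie in the same block if and only if they are joined by two edge-disjoint paths. In a lattice tree every block is a single vertex.

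For $r\in\{2,3\}$, an \emph{$r$-junction} is a tuple $\bJ=(J,(u_i,e_i)_{i\leq r})$, where $J$ is a polymer, the vertices $u_1=o,u_2,\dots,u_r$ lie in one block of $J$, and $e_i\in\cN$. Put $|\bJ|=|J|+r$ and $w(\bJ)=z_c^{|\bJ|}$. Rooted polymers $A_1,\dots,A_r$ \emph{fit} $\bJ$ if $J$ and the translates $A_i+u_i+e_i$ are pairwise vertex-disjoint. Adding the edges $\{u_i,u_i+e_i\}$ then produces a polymer, of which the $A_i$ are the \emph{arms}.

Three vertices of a polymer have a median block in the tree of blocks. We call the triple \emph{generic} if none of them lies in that block. Cutting the bridges that lead from the median block towards the three vertices then gives, up to translation, a $3$-junction and three arms with one marked vertex each. For a non-generic triple the same operation gives at most two arms. Let $\varpi_m$ be the total weight of the $3$-junctions with $m\leq|\bJ|\leq m+3$. Since $b_0=1$, the weight of the translation classes of $n$-edge polymers with a non-generic triple is at most $C(\varpi*b*b)_n$.

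A triple of edges $(f_1,f_2,f_3)$ is \emph{generic} if the polymer can be glued from a $3$-junction and three arms in such a way that $f_i$ belongs to the $i$-th arm or is the edge that attaches it. This decomposition is unique, by uniqueness of the median. A triple of edges is generic whenever some triple of their endpoints is. An arm with $k$ edges offers $k+1$ choices for $f_i$. Counting triples of edges, we obtain
\begin{equation}\label{eq:three}
\begin{split}
n^3\tau_n={}&\sum_{\bJ}w(\bJ)\sum_{k_1+k_2+k_3=n-|\bJ|}b_{k_1}b_{k_2}b_{k_3}\,
\bP_{k_1}\otimes\bP_{k_2}\otimes\bP_{k_3}[\text{fit }\bJ]\\
&+O\bigl((\varpi*b*b)_n\bigr).
\end{split}
\end{equation}

\subsection{Chains}

A \emph{link} is a triple $\omega=(U,u,e)$, where $U$ is a rooted polymer, called the \emph{bead}, $u$ lies in the block of $o$ in $U$, and $e\in\cN$. Put $|\omega|=|U|+1$ and $w(\omega)=z_c^{|\omega|}$. The set $\Sigma$ of links is countable.

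A finite or infinite sequence of links $\omega_i=(U_i,u_i,e_i)$ is laid out in $\Z^d$ by translating $U_i$ by $x_i=\sum_{l<i}(u_l+e_l)$ and joining $x_i+u_i$ to $x_{i+1}$. It is a \emph{chain} if the translated beads are pairwise vertex-disjoint. In expressions such as $y\in\eta$ or $\eta\cap\eta'$, a chain stands for the set of vertices of its beads.

For a chain $\gamma$ with $k$ links, put $|\gamma|=\sum_i|\omega_i|$, $w(\gamma)=z_c^{|\gamma|}$ and $S_\gamma=\gamma-x_{k+1}$. A rooted polymer $A'$ that avoids $S_\gamma$ can be attached at $x_{k+1}$, which gives a rooted polymer $\gamma A'$. Conversely, cutting the first $k$ bridges that separate $o$ from a given vertex writes a polymer in this form.

We say that $A$ \emph{begins with} $\gamma$ if $A=\gamma A'$ with $|A'|>|\gamma|$. For each $k$, a polymer begins with at most one chain of $k$ links. This is because the far sides of two bridges, as seen from $o$, are nested or disjoint. We write $[\gamma]$ both for the event that $A$ begins with $\gamma$ and for the corresponding cylinder of $\Sigma^\N$.

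\subsection{Adding an edge}

A \emph{pendant edge} for $A$ is an edge of the lattice with exactly one endpoint in $A$. We use Madras' ratio limit theorem \cite[Theorem 2.2 and Section 3.5]{Ma}, which states that $t_n/t_{n+1}\to z_c$ for all our models.

\begin{lemma}\label{lem:add}
We have $a_{n+1}/a_n\to1$. Let $A$ have law $\bP_n$ and let $A^+$ be obtained by adding a uniformly chosen pendant edge. Then the total variation distance between the law of $A^+$ and $\bP_{n+1}$ tends to $0$. The added edge avoids any given finite set with probability tending to $1$.
\end{lemma}

\begin{proof}
Let $\alpha(A)$ be the number of pendant edges and $\ell(A)$ the number of vertices of degree one. By isoperimetry, $\alpha(A)\geq c|A|^{1-1/d}$, which gives the last assertion. Deleting a vertex of degree one changes $\alpha$ by $O(1)$ and decreases $\ell$ by at most $1$. Counting additions of one edge, and then of two successive edges, in two ways yields
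\[
\frac{t_{n-1}}{t_n}=(1+o(1))\,\oE_n\Bigl[\frac{\ell}{\alpha}\Bigr],\qquad
\frac{t_{n-2}}{t_n}\geq(1+o(1))\,\oE_n\Bigl[\frac{\ell(\ell-1)}{\alpha^2}\Bigr].
\]
The left sides tend to $z_c$ and $z_c^2$. Hence $\ell/\alpha\to z_c$ in $L^2(\oP_n)$, and so in $L^2(\bP_n)$. The law of $A^+$ has density
\[
\frac{a_{n+1}}{z_ca_n}\,(1+o(1))\,\frac{\ell+O(1)}{\alpha}
\]
with respect to $\bP_{n+1}$, where the $O(1)$ accounts for the fact that the root cannot be deleted. This density has mean $1$, and the first two assertions follow.
\end{proof}

\section{Scaling limit results under the square condition}\label{s:thms}

Let $G=\sum_nG_n$ be the critical two-point function, and let $\psi_r(x)=e^{-|x|^2/(2r^2)}$.

\begin{definition}
Condition $(\square)$ holds if $(G*G*G*G)(o)<\infty$, that is, if $G*G\in\ell^2(\Z^d)$. Condition (TP) holds if there is $c_*\in(0,\infty)$ such that, as $r\to\infty$,
\[
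\sum_x\psi_r(x)G(x)\sim c_*r^2\qquad\text{and}\qquad\sum_x\psi_r(x)(G*G)(x)=O(r^4).
\]
\end{definition}

\begin{theorem}\label{thm:count}
Under $(\square)$ there is $C_0\in(0,\infty)$ such that $t_n\sim C_0n^{-5/2}z_c^{-n}$.
\end{theorem}

Put $s_n=\oE_n|V_1-V_2|^2$ and $\sigma_n=(s_n/(d\,\mathfrak m))^{1/2}$. Up to a constant, $\sigma_n$ is the radius of gyration.

\begin{theorem}\label{thm:limit}
Under $(\square)$, the sequence $\sigma_n$ is regularly varying with index $1/4$, and there are $\cgr,\cres\in(0,\infty)$ such that, under $\bP_n$,
\[
\cX_n=\Bigl(A,\ \frac{d_A}{\cgr\sqrt n},\ \frac{R_A}{\cres\sqrt n},\ m_A,\ o,\ x\mapsto\frac{x}{\sigma_n}\Bigr)
\]
converges in distribution to $\fX$ for $\dG$. Jointly with this, the conditional law given $A$ of
\[
\bigl(\sigma_n^{-1}X^A_{\cres n^{3/2}t}\bigr)_{t\geq0}
\]
converges in distribution to the conditional law of $\BISE$ given $\fX$.
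\end{theorem}

\begin{theorem}\label{thm:power}
Under $(\square)$ and {\rm(TP)}, we have $\sigma_n\sim\sigma n^{1/4}$ for some $\sigma\in(0,\infty)$, and all the conclusions of Theorem~\ref{main} hold.
\end{theorem}

\emph{We assume $(\square)$ from here to the end of Section~\ref{s:limit}.} It is used in two ways. First, the functions
\[
H_r=\sum_{k+l\geq r}G_k*G_l,\qquad r\geq0,
\]
belong to $\ell^2(\Z^d)$, and $\|H_r\|_2\to0$ as $r\to\infty$ by dominated convergence. Second, links and junctions have finite total weight.

\begin{lemma}\label{lem:sum}
The following sums are finite:
\[
\sum_{\omega\in\Sigma}w(\omega)\bigl(1+d_U(o,u)\bigr),\qquad
\sum_{2\text{-junctions}}w(\bJ)\bigl(1+d_J(u_1,u_2)\bigr),\qquad
\sum_{3\text{-junctions}}w(\bJ).
\]
\end{lemma}

\begin{proof}
By Section~\ref{s:split}, the weight of the polymers that contain edge-disjoint paths from $x_i$ to $y_i$, $i\leq k$, is at most $\prod_iG(y_i-x_i)$. In a link, choose two edge-disjoint paths from $o$ to $u$, which are trivial if $u=o$. The first has at least $1+d_U(o,u)$ vertices. Summing over one of these vertices bounds the first sum by $C(G*G*G)(o)$. This is finite because $G(o)\geq1$. The second sum is a constant multiple of the first.

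In a $3$-junction, choose edge-disjoint paths $P,P'$ from $u_1$ to $u_2$. Choose also two edge-disjoint paths from $u_3$ to $u_1$, and stop them when they first meet $P\cup P'$, at $x$ and $y$. If $x$ and $y$ both lie on $P$, or both on $P'$, then the three pairs of points $u_i$ are joined by edge-disjoint paths. This case contributes at most $C(G*G*G)(o)$. Otherwise there are six edge-disjoint paths joining each of $x,y$ to each $u_i$. This case contributes at most $C\sum_y(G*G)(y)^3<\infty$.
\end{proof}

\section{Construction of the local limit}\label{s:local}

\subsection{Uniqueness of the conformal measure}

\begin{definition}
Let $\mu$ be a finite measure on $\Sigma^\N$ that is carried by chains. It is \emph{conformal} if, for every link $\omega$ and every Borel set $E$,
\begin{equation}\label{eq:conformal}
\mu[\omega E]=w(\omega)\,\mu[\eta\in E,\ \eta\cap S_\omega=\emptyset],
\end{equation}
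where $\omega E=\{\omega\eta:\eta\in E\}$. It is \emph{tempered} if for every $\epsilon>0$ there is a measure $\mu_\epsilon\leq\mu$ such that $\mu-\mu_\epsilon$ has mass at most $\epsilon$ and $y\mapsto\mu_\epsilon[y\in\eta]$ belongs to $\ell^2(\Z^d)$.
\end{definition}

A measure dominated by a tempered measure is tempered.

Call two infinite chains \emph{equivalent} if they have the forms $\gamma\xi$ and $\tilde\gamma\xi$, with $\gamma,\tilde\gamma$ finite. For instance, if the graph of a chain is re-rooted at one of its vertices, then cutting the bridges that separate the new root from infinity gives an equivalent chain. If $\mu$ is conformal and both $\gamma\xi$ and $\tilde\gamma\xi$ are chains for all $\xi\in E$, then $\mu[\gamma E]/w(\gamma)=\mu[\tilde\gamma E]/w(\tilde\gamma)$. There are countably many finite chains, so we have the following principle.
\begin{itemize}
\item[$(*)$] Let $\mathcal S$ be a Borel set of $r$-tuples of chains. If a product of conformal measures charges the set of tuples that are coordinatewise equivalent to a member of $\mathcal S$, then it charges $\mathcal S$.
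\end{itemize}

\begin{lemma}\label{lem:slide}
Let $\mu,\mu'$ be nonzero, tempered and conformal.
\begin{enumerate}
\item There is $e\in\cN$ such that $\mu'\otimes\mu[\eta'\cap(\eta+e)=\emptyset]>0$.
\item For $r=2,3$ there is an $r$-junction $\bJ$ such that $\mu^{\otimes r}[\text{\rm fit }\bJ]>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\mu'_\epsilon\otimes\mu_\epsilon[\eta'\cap(\eta+x)\neq\emptyset]\leq\sum_y\mu'_\epsilon[y\in\eta']\,\mu_\epsilon[y-x\in\eta].
\]
The right side is a convolution of two functions in $\ell^2$, so it tends to $0$ as $|x|\to\infty$. Thus, for some $x$, the chains $\eta'$ and $\eta+x$ are disjoint with positive measure. They intersect when $x=o$. Moving $x$ one step at a time, we find $x_0\in\Z^d$ and $e\in\cN$ such that, with positive measure, $\eta'$ meets $\eta+x_0$ and avoids $\eta+x_0+e$. Re-root $\eta'$ and $\eta+x_0$ at a common vertex and apply $(*)$. This proves (1).

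By (1), two chains $\eta_1$ and $\eta_2+e$ are disjoint with positive $\mu^{\otimes2}$-measure. Join them by the edge $\{o,e\}$. The same argument shows that, with positive $\mu^{\otimes3}$-measure, some translate of a third chain is disjoint from this graph and adjacent to it. Join it to the graph by one edge. The tree of blocks of the resulting graph has three ends. Cutting the three bridges that lead from their median towards these ends gives a $3$-junction and three chains that fit it. These chains are equivalent to the original ones, so $(*)$ gives the case $r=3$. Forgetting the third arm gives the case $r=2$.
\end{proof}

\begin{proposition}\label{prop:unique}
There is at most one tempered conformal probability measure.
\end{proposition}

\begin{proof}
Let $\mu,\mu'$ be nonzero, tempered and conformal.

\step{Step 1: A stationary measure.}
A two-sided sequence of links $(U_i,u_i,e_i)_{i\in\Z}$ is the same thing as a triple $(\eta',e_0,\eta)$. Here $\eta$ consists of the links with $i\geq1$, and $\eta'$ is the past read backwards: its $i$-th link is $(U_{1-i}-u_{1-i},-u_{1-i},-e_{-i})$. Let $\pi_{\mu',\mu}$ be the product of $\mu'$, counting measure on $\cN$, and $\mu$, restricted to $\{\eta'\cap(\eta+e_0)=\emptyset\}$. This is a finite measure on $\Sigma^\Z$, and it is nonzero by Lemma~\ref{lem:slide}.

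Describe a two-sided sequence by one pair $(U,u)$, the two steps adjacent to it, and the two one-sided sequences $\xi',\xi$ that lead away from it. If $(U,u)$ has index $1$, then the conformality of $\mu$ shows that in these coordinates
\[
\pi_{\mu',\mu}=z_c^{|U|+1}\,\mathbf 1\{\text{all beads are disjoint}\}\,\mu'(d\xi')\,\mu(d\xi).
\]
If $(U,u)$ has index $0$, the conformality of $\mu'$ gives the same expression. Hence $\pi_{\mu',\mu}$ is shift invariant.

\step{Step 2: All these measures are proportional.}
Let $f$ be the indicator of a cylinder. Let $f^+$ and $f^-$ be the upper limits of its forward and backward ergodic averages. They are functions of $\eta$ and of $\eta'$ respectively, and neither changes when the first link is deleted. By Birkhoff's theorem, $f^+=f^-$ almost everywhere for every measure constructed in Step 1.

For $x\in\R$, the restrictions of $\mu$ to $\{f^+>x\}$ and of $\mu'$ to $\{f^-\leq x\}$ are tempered and conformal. If both were nonzero, Step 1 would give a nonzero stationary measure under which $f^+>f^-$. So one of them vanishes. The same holds for $\{f^+\leq x\}$ and $\{f^->x\}$. Therefore $f^+$ under $\mu$ and $f^-$ under $\mu'$ are almost everywhere equal to the same constant. Since $\mu$ and $\mu'$ can be varied separately, this constant depends only on $f$. It is the mean of $f$ under the normalization of $\pi_{\mu',\mu}$. Hence this normalization does not depend on $\mu$ or $\mu'$.

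\step{Step 3: Conclusion.}
Suppose that $\mu_1\neq\mu_2$ are tempered conformal probability measures. Equation \eqref{eq:conformal} says that the restriction of a measure to $[\omega]$, transported by the shift, equals the measure multiplied by a fixed nonnegative function. This property passes to $\mu_1-\mu_2$, and then to its positive and negative parts $\mu^\pm$. These parts are nonzero, tempered and mutually singular. So $\pi_{\mu_1,\mu^+}$ and $\pi_{\mu_1,\mu^-}$ are nonzero and mutually singular, which contradicts Step 2.
\end{proof}

\subsection{Tame sequences}

We cannot yet control $\bP_n$ for each $n$, so we work with mixtures of these laws.

\begin{definition}
A sequence $(\nu_j)$ of mixtures of the laws $\bP_n$ is \emph{tame} if $|A|\to\infty$ in probability and the following hold.
\begin{itemize}
\item[(T1)] For all $k$ and $\epsilon>0$ there is $M$ such that, for large $j$, with $\nu_j$-probability at least $1-\epsilon$ the polymer begins with a chain $\gamma$ of $k$ links with $|\gamma|\leq M$.
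\item[(T2)] For all $\epsilon>0$ there are a constant $C_\epsilon$ and events $E_j$ such that, for large $j$, we have $\nu_j[E_j]\geq1-\epsilon$ and
\[
\nu_j[E_j,\ y\in A,\ d_A(o,y)\geq r]\leq C_\epsilon H_r(y)\qquad\text{for all }y\in\Z^d,\ r\geq0.
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:grand}
The measures $\nu^t=B(t)^{-1}\sum_nb_ne^{-nt}\bP_n$ are tame along any sequence $t\downarrow0$.
\end{lemma}

\begin{proof}
Since $B(t)\to\infty$, the size tends to infinity. For $x\in A$, call $(A,x)$ \emph{bad} unless $A=\gamma A'$, where $x$ lies in the part $A'$ and $\gamma$ is a chain of $k$ links with $|\gamma|\leq M$. Let $b^{k,M}_n$ be the weight of the bad pairs with $n$ edges. By Lemma~\ref{lem:sum}, the pairs with fewer than $k$ bridges between $o$ and $x$ have finite total weight. By the same lemma, the weight $\epsilon_{k,M}$ of the chains of $k$ links with $|\gamma|>M$ tends to $0$ as $M\to\infty$. Thus
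\begin{equation}\label{eq:bad}
\sum_nb_n^{k,M}e^{-nt}\leq C_k+\epsilon_{k,M}B(t).
\end{equation}
If $|A|=n>2M$ and the event in (T1) fails, then every pair $(A,x)$ is bad. So this failure has $\bP_n$-probability at most $Cb_n^{k,M}/b_n$, and (T1) follows.

For (T2), no exceptional event is needed. Bound the factor $n+1$ in $b_n$ by a constant times a sum over $x\in A$, and split $(A,y,x)$. The first two pieces have at least $d_A(o,y)$ edges in total, so they contribute at most $H_r(y)$. The third contributes at most $B(t)$.
\end{proof}

\subsection{Decoupling and gluing}

A uniformly bounded sequence $(F_j)$ of complex functions of rooted polymers is \emph{slow} if, for every link $\omega$, we have $F_j(A')-F_j(A)\to0$ as $\min(j,|A|)\to\infty$. The convergence is required to be uniform over $A$, and over all $A'$ that equal $\omega A$ or are obtained from $A$ by adding a pendant edge.

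\begin{proposition}\label{prop:glue}
There is a unique tempered conformal probability measure $\mu_\infty$. Put $q(\bJ)=\mu_\infty^{\otimes r}[\text{\rm fit }\bJ]$ for an $r$-junction $\bJ$.
\begin{enumerate}
\item If $(\nu_j)$ is tame and $(F_j)$ is slow, then for every finite chain $\gamma$,
\[
\nu_j[F_j;[\gamma]]=\nu_j[F_j]\,\mu_\infty[\gamma]+o(1).
\]
\item If $(\nu_{j,i})_j$ is tame and $(F_{j,i})_j$ is slow for each $i\leq r$, then for every $r$-junction $\bJ$,
\[
\Bigl(\bigotimes_{i\leq r}\nu_{j,i}\Bigr)\Bigl[\prod_{i\leq r}F_{j,i}(A_i);\ \text{\rm fit }\bJ\Bigr]=q(\bJ)\prod_{i\leq r}\nu_{j,i}[F_{j,i}]+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) we may assume that $0\leq F_j\leq1$. Every subsequence has a further subsequence along which $\mu[\gamma]=\lim\nu_j[F_j;[\gamma]]$ exists for all $\gamma$, including the empty chain. By (T1), $\mu[\gamma]=\sum_\omega\mu[\gamma\omega]$. So these numbers define a measure $\mu$ on infinite chains, of mass $\lim\nu_j[F_j]$. Applying the same construction to $F_j\mathbf 1_{E_j}$ gives measures $\mu_\epsilon$ with $\mu_\epsilon[y\in\eta]\leq C_\epsilon H_0(y)$. Hence $\mu$ is tempered.

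We check that it is conformal. For a link $\omega$, a finite chain $\gamma$ and large $n$,
\[
\bE_n[F_j;[\omega\gamma]]=w(\omega)\frac{a_{n-|\omega|}}{a_n}\,\bE_{n-|\omega|}\bigl[F_j(\omega A);\ [\gamma],\ A\cap S_\omega=\emptyset\bigr].
\]
The event on the right is unaffected by adding pendant edges away from a fixed finite set. Apply Lemma~\ref{lem:add} $|\omega|$ times, use that $F_j$ is slow, and average over $n$. We get
\[
\nu_j[F_j;[\omega\gamma]]=w(\omega)\,\nu_j[F_j;\ [\gamma],\ A\cap S_\omega=\emptyset]+o(1).
\]
A vertex outside the first $k$ beads is at graph distance at least $k$ from $o$. By (T1) and (T2), if we only require the first $k$ beads to avoid $S_\omega$, then the last integral changes by at most $\epsilon+C_\epsilon|S_\omega|\,\|H_k\|_2+o(1)$. Letting $j\to\infty$, then $k\to\infty$, and then $\epsilon\to0$ gives \eqref{eq:conformal} for cylinders, and hence for all Borel sets.

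Taking $F_j=1$ and the measures of Lemma~\ref{lem:grand} shows that $\mu_\infty$ exists. By Proposition~\ref{prop:unique} it is unique, and every subsequential limit $\mu$ is a multiple of it. This proves (1).

For (2), suppose that the first $k$ beads of the $A_i$ fit $\bJ$ but the $A_i$ themselves do not. Then some vertex of some arm, at distance at least $k$ from the root of that arm, falls on $J$ or on another arm. By (T2) and the Cauchy--Schwarz inequality, this has probability at most
\[
3\epsilon+C_{\epsilon,\bJ}\|H_k\|_2(1+\|H_0\|_2).
\]
By (T1) and part (1), the assertion holds when fitting is required only of the first $k$ beads, on both sides. Let $k\to\infty$ and then $\epsilon\to0$.
\end{proof}

Define
\[
\kappa=\tfrac12\,\mu_\infty[\deg(o)],\qquad v=\sum_{3\text{-junctions}}w(\bJ)q(\bJ).
\]
We have $0<\kappa<\infty$, and $0<v<\infty$ by Lemmas~\ref{lem:sum} and~\ref{lem:slide}. The degree of the root is a bounded function of the first link. So, for tame $(\nu_j)$ and slow $(F_j)$,
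\begin{equation}\label{eq:deg}
\nu_j[\deg_A(o)F_j]=2\kappa\,\nu_j[F_j]+o(1).
\end{equation}

\section{The number of polymers of a given size}\label{s:count}

Put $\beta=(\kappa/(2\pi v))^{1/2}$. In this section we show that
\begin{equation}\label{eq:sharp}
b_n\sim\beta n^{-1/2}\qquad\text{and}\qquad\tau_n\sim\kappa\beta n^{-5/2}.
\end{equation}

\subsection{The generating function}

Let $\tilde B(u)=\beta\sqrt\pi\,(1-e^{-u})^{-1/2}$.

\begin{lemma}\label{lem:circle}
As $t\downarrow0$, we have $\sup_{|\theta|\leq\pi}|B(t+\ii\theta)-\tilde B(t+\ii\theta)|=o(t^{-1/2})$.
\end{lemma}

\begin{proof}
Let $f(u)=\sum_nn^2\tau_ne^{-nu}$, and write $u=t+\ii\theta$ with $t>0$.

\step{Step 1: A differential equation.}
Along any sequence $u\to0$, the functions $F(A)=e^{-\ii\theta|A|}$ are slow, and $\nu^t[F]=B(u)/B(t)$. By \eqref{eq:root} and \eqref{eq:deg},
\begin{equation}\label{eq:fB}
f(u)=\kappa B(u)+o(B(t)).
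\end{equation}
Multiply \eqref{eq:three} by $e^{-nu}$ and sum over $n$. The error term contributes $O(B(t)^2)$, since $\varpi$ is summable. Proposition~\ref{prop:glue} and dominated convergence over $\bJ$ give $-f'(u)=vB(u)^3+o(B(t)^3)$. With $v'=v/\kappa^3$, this reads
\begin{equation}\label{eq:ode}
f'(u)=-v'f(u)^3+o(f(t)^3)\qquad\text{as }u\to0.
\end{equation}
No relation between $t$ and $\theta$ is assumed here.

On the real axis, $(f^{-2})'\to2v'$ and $f\to\infty$, so $f(t)\sim(2v't)^{-1/2}$. The functions $u\mapsto t^{1/2}f(tu)$ are locally bounded on the right half-plane as $t\downarrow0$. By Vitali's theorem, $f(u)\sim(2v'u)^{-1/2}$ in every sector $|\theta|\leq Kt$. With \eqref{eq:fB}, this proves the estimate of the lemma in these sectors.

\step{Step 2: Outside the sectors.}
Fix $\epsilon>0$ with $v'\epsilon^2\leq1/8$. Take any $K\geq1$ with $|2v'(1+\ii K)|^{-1/2}<\epsilon$. By Step 1 there is $\theta_0>0$ with the following properties. For $t,|\theta|\leq\theta_0$, the errors in \eqref{eq:fB} and \eqref{eq:ode} are at most $\epsilon t^{-1/2}$ and $\epsilon t^{-3/2}/8$. Moreover $|f(t_0+\ii\theta)|<\epsilon t_0^{-1/2}$ whenever $0<|\theta|\leq\theta_0$ and $t_0=|\theta|/K$.

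Fix such a $\theta$ and let $t$ decrease from $t_0$. As long as $|f(t+\ii\theta)|\leq\epsilon t^{-1/2}$, equation \eqref{eq:ode} gives $|f'(t+\ii\theta)|\leq\epsilon t^{-3/2}/4$, and therefore
\[
|f(t+\ii\theta)|<\epsilon t_0^{-1/2}+\tfrac\epsilon2\bigl(t^{-1/2}-t_0^{-1/2}\bigr)\leq\epsilon t^{-1/2}.
\]
By continuity this bound holds for all $t\leq t_0$. Hence $|B(u)|\leq2\kappa^{-1}\epsilon t^{-1/2}$ for $Kt\leq|\theta|\leq\theta_0$.

For $\theta_0\leq|\theta|\leq\pi$ we use Lemma~\ref{lem:add}:
\[
|1-e^{-u}|\,|B(u)|\leq1+\sum_{n\geq1}|b_n-b_{n-1}|e^{-nt}=o(B(t)).
\]
Finally $|\tilde B(u)|\leq C(Kt)^{-1/2}$ for $Kt\leq|\theta|\leq\pi$. Since $\epsilon$ can be taken arbitrarily small and $K$ arbitrarily large, the lemma follows.
\end{proof}

In particular,
\begin{equation}\label{eq:average}
\sum_{k\leq n}b_k\leq C\sqrt{n+1}.
\end{equation}

\subsection{Pointwise estimates}

\begin{lemma}\label{lem:point}
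We have $b_n\leq C(n+1)^{-1/2}$ and $(b*b*b)_n\sim2\pi\beta^3\sqrt n$.
\end{lemma}

\begin{proof}
Let $b_n'=(n+1)b_n$ and $I_k(t)=\bigl(\sum_n(n+1)^{2k}b_n^2e^{-2nt}\bigr)^{1/2}$. By \eqref{eq:skeleton}, we have $(n+1)^2b_n\leq C(b'*b*b)_n$ and $\sum_nb'_ne^{-nt}\leq Ct^{-3/2}$. Parseval's identity gives
\[
I_2(t)^2\leq C\int_{-\pi}^\pi\Bigl|\sum_nb'_ne^{-n(t+\ii\theta)}\Bigr|^2\,|B(t+\ii\theta)|^4\,d\theta.
\]
The integrand is at most $Ct^{-5}$, and we use this for $|\theta|\leq Kt$. For $|\theta|>Kt$, Lemma~\ref{lem:circle} gives $|B(t+\ii\theta)|^2\leq(C/K+o(1))/t$. Fixing a large $K$, we find that for all small $t$,
\[
I_2(t)\leq Ct^{-2}+\frac{I_1(t)}{2t}.
\]
By the Cauchy--Schwarz inequality, $-I_1'\leq I_2$. Hence $-(t^{1/2}I_1)'\leq Ct^{-3/2}$, and so $I_1(t)\leq C/t$ for small $t$. It follows that
\begin{equation}\label{eq:l2}
\sum_{N\leq k\leq3N}b_k^2\leq C\qquad\text{for all }N\geq0.
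\end{equation}

Up to a factor $6$, we may restrict the sum $(b*b*b)_n$ to indices $k\geq l\geq m$. Then $n/3\leq k\leq n$. Consider the terms with $2^i\leq l+1<2^{i+1}$. For fixed $m$, the sum of $b_lb_{n-m-l}$ over these $l$ is bounded, by \eqref{eq:l2} and the Cauchy--Schwarz inequality. The sum of $b_m$ over $m<2^{i+1}$ is at most $C2^{i/2}$, by \eqref{eq:average}. Summing over $i$ gives $(b*b*b)_n\leq C\sqrt{n+1}$. The first assertion now follows from \eqref{eq:skeleton}.

Take $t=1/n$. By the first assertion and the Hausdorff--Young inequality, the $L^{5/2}$ norm of $\theta\mapsto B(t+\ii\theta)$ on $[-\pi,\pi]$ is $O(n^{1/10})$. The same holds for $\tilde B$. By Lemma~\ref{lem:circle},
\[
\int_{-\pi}^\pi|B^3-\tilde B^3|\,d\theta\leq C\sup_\theta|B-\tilde B|^{1/2}\int_{-\pi}^\pi(|B|+|\tilde B|)^{5/2}\,d\theta=o(\sqrt n).
\]
So the coefficients of $e^{-nu}$ in $B^3$ and $\tilde B^3$ differ by $o(\sqrt n)$. The latter is asymptotic to $\beta^3\pi^{3/2}\sqrt n/\Gamma(3/2)=2\pi\beta^3\sqrt n$.
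\end{proof}

In particular, the sequences $b*b$ and $\varpi*b*b$ are bounded.

\begin{lemma}\label{lem:canon}
The laws $\bP_n$ are tame along any sequence $n\to\infty$ on which $\sqrt n\,b_n$ is bounded away from $0$.
\end{lemma}

\begin{proof}
Let $(A,x)$ be a bad pair, as in the proof of Lemma~\ref{lem:grand}, and let $y\in A$. If $(o,x,y)$ is generic, then the arm that contains $o$, rooted at $o$ and marked at the vertex where it is attached, is again a bad pair. Summing over $y$ and using \eqref{eq:bad} with $t=1/n$, we get
\[
nb_n^{k,M}\leq C(b^{k,M}*\varpi*b*b)_n+C(\varpi*b*b)_n\leq C_k+C\epsilon_{k,M}\sqrt n.
\]
Dividing by $nb_n\geq c\sqrt n$ proves (T1).

Let $E$ be the event that $A$ has two bridges whose far sides are disjoint and have at least $\delta n$ edges each. If $E$ fails, then every triple $(o,x,y)$ is non-generic or has an arm with fewer than $\delta n$ edges. Hence
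\[
nb_n\,\bP_n[E^c]\leq C+C\sum_{l\leq\delta n}b_l\leq C+C\sqrt{\delta n},
\]
and $\bP_n[E^c]\leq C\sqrt\delta+o(1)$.

If $E$ holds and $y\in A$, then one of the two far sides does not contain $y$. It has at least $c\delta n$ vertices $x$. For each of them, the splitting of $(A,y,x)$ can be chosen so that this whole side lies in the third piece. Therefore
\[
c\delta n\,a_n\,\bP_n[E,\ y\in A,\ d_A(o,y)\geq r]\leq H_r(y)\max_{l\geq\delta n}b_l\leq C(\delta n)^{-1/2}H_r(y).
\]
Since $na_n\geq cn^{-1/2}$ along our sequence, this is (T2).
\end{proof}

\begin{proof}[Proof of \eqref{eq:sharp} and of Theorem~\ref{thm:count}]
Fix $\bJ$ and consider the inner sum in \eqref{eq:three}. The terms in which some $k_i\leq\delta n$, or some $\sqrt{k_i}\,b_{k_i}\leq\delta$, contribute at most $C\sqrt{\delta n}+C$ by Lemma~\ref{lem:point}, even without the probability factor. On the other terms, the probability of fitting tends to $q(\bJ)$ uniformly, by Lemma~\ref{lem:canon} and Proposition~\ref{prop:glue}. So the inner sum is $2\pi\beta^3q(\bJ)\sqrt n+o(\sqrt n)$. It is at most $C\sqrt n$ for all $\bJ$. By dominated convergence,
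\[
n^3\tau_n\sim2\pi v\beta^3\sqrt n=\kappa\beta\sqrt n.
\]
This proves Theorem~\ref{thm:count}. It also gives $b_n\asymp n^{-1/2}$, so the whole sequence $(\bP_n)$ is tame. Then \eqref{eq:root} and \eqref{eq:deg} give $n^2\tau_n\sim\kappa b_n$.
\end{proof}

In particular $\bP_n$ converges locally to $\mu_\infty$, which is thus the law of the incipient infinite tree or animal.

\subsection{Three independent arms}\label{s:arms}

Sample $A$ from $\oP_n$ together with three independent uniform edges. If they are generic, let $\bJ$ and $A_1,A_2,A_3$ be the junction and the arms, and let $N_i=|A_i|$. Otherwise set $N_i=0$.

\begin{proposition}\label{prop:arms}
The triple is generic with probability tending to $1$, and $|\bJ|$ is tight. The vector $N/n$ converges in law to $\Delta$, and
\begin{equation}\label{eq:marginal}
\sum_{k=1}^n\Bigl|\oP_n[N_i=k]-\frac1{2\sqrt{kn}}\Bigr|\to0.
\end{equation}
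If $(F_{n,i})_n$ is slow for $i\leq3$, then
\[
\oE_n\Bigl[\prod_iF_{n,i}(A_i)\Bigm|N\Bigr]-\prod_i\bE_{N_i}[F_{n,i}]\to0\qquad\text{in probability.}
\]
\end{proposition}

\begin{proof}
Fix a junction $\bJ_0$ and $\delta>0$. The decomposition behind \eqref{eq:three}, together with \eqref{eq:sharp} and Proposition~\ref{prop:glue}, gives
\[
\oE_n\Bigl[\prod_iF_{n,i}(A_i);\ \bJ=\bJ_0,\ N=k\Bigr]
=\frac{w(\bJ_0)}{2\pi v\sqrt{nk_1k_2k_3}}\Bigl(q(\bJ_0)\prod_i\bE_{k_i}[F_{n,i}]+o(1)\Bigr),
\]
uniformly over $k_i\geq\delta n$ with $k_1+k_2+k_3=n-|\bJ_0|$. The density of $\Delta$ is $(2\pi\sqrt{x_1x_2x_3})^{-1}$, and each $\Delta_i$ has density $(2\sqrt x)^{-1}$. With $F_{n,i}=1$, the main terms therefore account for a total probability arbitrarily close to $1$, once $\delta$ is small and $\bJ_0$ ranges over a large finite set. All the assertions follow.
\end{proof}

\section{The square condition implies the scaling limit}\label{s:limit}

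\subsection{Moments}

\begin{lemma}\label{lem:mean}
There are $\cgr,\cres\in(0,\infty)$ such that
\[
\oE_n[d_A(V_1,V_2)]\sim\mathfrak m\,\cgr\sqrt n\qquad\text{and}\qquad\oE_n[R_A(V_1,V_2)]\sim\mathfrak m\,\cres\sqrt n.
\]
\end{lemma}

\begin{proof}
Let $D$ be either metric. Then $D(V_1,V_2)$ is the number of bridges between $V_1$ and $V_2$, plus the sum, over the blocks on the way, of the distance from the entrance point to the exit point.

Realize $V_i$ as a uniform endpoint of a uniform edge $f_i$. Consider all ways of gluing $A$ from a $2$-junction $\bJ$ and two arms so that $f_i$ belongs to the $i$-th arm or attaches it. Let $\tilde D$ be the sum of $1+D_J(u_1,u_2)$ over these decompositions. Each block strictly between those of $V_1$ and $V_2$ gives exactly one decomposition. Only the two end blocks can give another, and then $u_1,u_2$ are their entrance and exit points. Hence $|D(V_1,V_2)-\tilde D|$ is at most $2$ plus the graph distances crossed in the two end blocks. Cutting off the first link and using Lemma~\ref{lem:sum}, we see that $n^2\tau_n$ times the mean of this error is at most $(g*b)_n$ for a summable sequence $g$. It therefore tends to $0$. On the other hand,
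\[
n^2\tau_n\oE_n[\tilde D]=\sum_{\bJ}w(\bJ)\bigl(1+D_J(u_1,u_2)\bigr)\sum_{k+l=n-|\bJ|}b_kb_l\,\bP_k\otimes\bP_l[\text{fit }\bJ].
\]
The inner sum is bounded and tends to $\pi\beta^2q(\bJ)$. By Lemmas~\ref{lem:sum} and~\ref{lem:slide}, the right side has a limit in $(0,\infty)$. We conclude with \eqref{eq:sharp}.
\end{proof}

To bound higher moments, sample $A$ from $\bP_n$ with two independent uniform vertices $x,y$, and split $(A,x,y)$. Let $\bP_k^\bullet$ be the law of a sample from $\bP_k$ with one uniform vertex. By \eqref{eq:sharp}, the law of the three marked pieces is dominated by
\begin{equation}\label{eq:dom}
\frac{C}{\sqrt{n+1}}\sum_{k_1+k_2+k_3=n}\ \bigotimes_{i=1}^3\frac{\bP^\bullet_{k_i}}{\sqrt{k_i+1}}.
\end{equation}
This measure has bounded mass. Define
\[
\cK g(n)=\frac{C_*}{\sqrt{n+1}}\sum_{k=0}^n\frac{g(k)}{\sqrt{k+1}}.
\]
If $C_*$ is large enough, then \eqref{eq:dom} implies, for every nonnegative function $F$ of a marked rooted polymer,
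\begin{equation}\label{eq:kernel}
\bE_n\Bigl[\sum_{i=1}^3F(A_i)\Bigr]\leq\cK g(n),\qquad\text{where }g(k)=\bP_k^\bullet[F].
\end{equation}

Let $\epsilon_0=1/(4d)$. A \emph{scale} is a sequence $r_n\geq1$ such that $r_n(n+1)^{-\epsilon_0}$ is nondecreasing. For a scale and $p\geq1/\epsilon_0$ we have $\cK(r^p)(n)\leq C(p^{-1}+(n+1)^{-1})r_n^p$, where $C$ does not depend on $p$. So there are $p_0,n_0$ such that
\begin{equation}\label{eq:half}
\cK(r^p)(n)\leq\tfrac12r_n^p\qquad\text{for }p\geq p_0,\ n\geq n_0.
\end{equation}

\begin{lemma}\label{lem:rad}
Let $D$ be the graph distance or the Euclidean distance, and let $\rad(A)=\max_{x\in A}D(o,x)$. If $(r_n)$ is a scale and $\oE_n[D(V_1,V_2)]\leq Cr_n$, then $\bE_n[\rad(A)^p]\leq C_pr_n^p$ for all $p\geq1$.
\end{lemma}

\begin{proof}
We may take $p$ to be an integer with $p\geq p_0$. Let $M_j(n)=\bP^\bullet_n[D(o,x)^j]$. The hypothesis gives $M_1(n)\leq Cr_n$. Fix $n_1$, and let $\Lambda$ be the maximum of $1$ and of the ratios $M_p(n)/r_n^p$ for $n\leq n_1$. By H\"older's inequality, $M_j(k)\leq C_p\Lambda^{(j-1)/(p-1)}r_k^j$ for $1\leq j\leq p$ and $k\leq n_1$.

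In the splitting, $D_A(o,x)\leq D_{A_1}(o,u)+D_{A_2}(u,x)$. Expand the $p$-th power. Use \eqref{eq:kernel} and \eqref{eq:half} for the two extreme terms, and \eqref{eq:dom} for the others. For $n_0\leq n\leq n_1$ we get
\[
M_p(n)\leq\bigl(\tfrac12\Lambda+C_p\Lambda^{(p-2)/(p-1)}\bigr)r_n^p.
\]
Hence $\Lambda$ is bounded uniformly in $n_1$.

Next, $\rad(A)\leq D_{A_1}(o,u)+\max_i\rad(A_i)$, where the pieces are rooted at $u$. The first term has $L^p$ norm at most $C_pr_n$, by what precedes and \eqref{eq:kernel}. Let $\Lambda'=\max_{n\leq n_1}\bE_n[\rad(A)^p]^{1/p}/r_n$. Bounding $\max_i\rad(A_i)^p$ by the sum and using \eqref{eq:kernel} and \eqref{eq:half}, we find $\Lambda'\leq C_p+2^{-1/p}\Lambda'$. So $\Lambda'$ is also bounded uniformly in $n_1$.
\end{proof}

By Lemma~\ref{lem:mean}, this applies to the graph distance with $r_n=\sqrt{n+1}$.

\subsection{The recursion}

Let $Y_A(x,y)=(d_A(x,y),R_A(x,y),y-x)\in\R^{2+d}$. For an array $\xi=(\xi_{ab})_{a,b\in S}$ of vectors of $\R^{2+d}$, indexed by a finite set $S$, define
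\[
\varphi_n(\xi)=\oE_n\Bigl[\exp\Bigl(\ii\sum_{a,b\in S}\xi_{ab}\cdot Y_A(V_a,V_b)\Bigr)\Bigr],\qquad\varphi_0=1.
\]
Given a map $I:S\to\{1,2,3\}$, let $\xi^{I,i}$ be the array obtained by merging all the indices outside $I^{-1}(i)$, if there are any, into a single index and adding the corresponding entries.

\begin{lemma}\label{lem:rec}
Let $n\to\infty$ and $\xi\to0$, with $S$ fixed.
\begin{enumerate}
\item The value of $\varphi_n(\xi)$ changes by $o(1)$ if $\oP_n$ is replaced by $\bP_n$, whether or not one of the $V_a$ is also replaced by $o$.
\item Let $N$ be as in Section~\ref{s:arms}. Given $N$, let the $I(a)$, $a\in S$, be independent and equal to $i$ with probability proportional to $N_i$ (uniform if $N=0$). Then
\[
\varphi_n(\xi)=\E\Bigl[\prod_{i=1}^3\varphi_{N_i}(\xi^{I,i})\Bigr]+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(A)$ be the conditional mean of the exponential given the rooted polymer $A$, with at most one $V_a$ replaced by $o$. Adding a pendant edge or a fixed link changes $m_A$ by $O(1/|A|)$ in total variation. It leaves $Y$ unchanged between old vertices, and it changes $Y(o,\cdot)$ by $O(1)$. So $F$ is slow as $\xi\to0$. By \eqref{eq:root} and \eqref{eq:deg},
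\[
\varphi_n(\xi)=\frac{\bE_n[\deg_A(o)F]}{\bE_n[\deg_A(o)]}=\bE_n[F]+o(1).
\]
This proves (1).

For (2), decompose $A$ as in Section~\ref{s:arms}, independently of the $V_a$. Up to an error $O(|\bJ|/n)$ in total variation, $V_a$ is obtained by choosing $I(a)$ and then sampling from $m_{A_{I(a)}}$. Let $p_i$ be the map that fixes the vertices of the $i$-th arm and sends every other vertex to the root of that arm. The arms are attached by bridges, so
\[
Y_A(x,y)=\sum_{i=1}^3Y_{A_i}(p_ix,p_iy)+O(|\bJ|).
\]
Since $|\bJ|$ is tight and $\xi\to0$, the last term is negligible. For each value of $I$, the conditional mean of the exponential is then a product of three slow functions of the arms, of the type considered in (1). Proposition~\ref{prop:arms} and part (1) complete the proof.
\end{proof}

\subsection{The radius of gyration}

\begin{lemma}\label{lem:rv}
The sequence $s_n$ is regularly varying with index $1/2$. For all $p\geq1$ and $n\geq1$, we have $\bE_n[\max_{x\in A}|x|^p]\leq C_p\sigma_n^p$.
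\end{lemma}

\begin{proof}
Put $s_0=0$ and define the scale
\[
r_n=(n+1)^{\epsilon_0}\max_{k\leq n}\frac{\max(1,s_k)^{1/2}}{(k+1)^{\epsilon_0}}.
\]
Lemma~\ref{lem:rad} applies to the Euclidean distance with this scale.

Apply Lemma~\ref{lem:rec}(2) to the characteristic function of $(V_2-V_1)/r_n$. The right side is the characteristic function of a sum of conditionally independent symmetric vectors, one for each $i\in\{I(1),I(2)\}$. Both laws have bounded fourth moments and the same subsequential limits. So their second moments differ by $o(1)$. When $N_i/n$ is close to $x$, the index $i$ is selected with probability close to $2x-x^2$. By \eqref{eq:marginal}, and since $s_k\leq r_n^2$ for $k\leq n$,
\begin{equation}\label{eq:srec}
s_n=\frac3{2n}\sum_{k=1}^n\Bigl(2(k/n)^{1/2}-(k/n)^{3/2}\Bigr)s_k+o(r_n^2).
\end{equation}

Call $n$ a \emph{record} if $s_n=r_n^2$. Each vertex has $m_A$-mass at most $C/n$, so $s_n\geq cn^{2/d}$. Hence there are infinitely many records. Let $n\to\infty$ through records, and put $S_m=\max_{k\leq m}s_k$. Then $S_n=s_n$. For $n\leq m\leq2n$ we have $r_m^2\leq2S_m$, so \eqref{eq:srec} gives
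\[
S_m\leq s_n+\frac Cn\sum_{k\leq m}S_k+o(S_m).
\]
By Gronwall's lemma, $S_{2n}\leq Cs_n$.

The functions $t\mapsto s_{\lceil nt\rceil}/s_n$ are thus bounded on $(0,2]$. By \eqref{eq:srec} they are asymptotically equicontinuous on compact subsets. Any subsequential limit $g$ is bounded and satisfies $g(1)=1$ and
\[
t^{5/2}g(t)=\frac32\int_0^t\bigl(2tx^{1/2}-x^{3/2}\bigr)g(x)\,dx.
\]
Differentiating twice gives the Euler equation $(t^{5/2}g)''=3t^{1/2}g+\frac32(t^{3/2}g)'$. Its solutions are the combinations of $t^{1/2}$ and $t^{-3}$. Hence $g(t)=\sqrt t$.

We have shown that $s_{\lceil nt\rceil}/s_n\to\sqrt t$ along records, locally uniformly on $(0,2]$. Since $2\epsilon_0<1/2$, every large record $n$ is followed by another record in $(n,2n]$. So every large integer lies in $[n,2n]$ for some record $n$. This gives regular variation along the whole sequence, and also $r_n^2\leq Cs_n$ for $n\geq1$.
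\end{proof}

\subsection{Identification of the limit}

For $x\in(0,1]$, let $x\circ\xi$ be the array obtained by multiplying the first two coordinates of each $\xi_{ab}$ by $x^{1/2}$, and the other $d$ coordinates by $x^{1/4}$. Let $\tilde\varphi_n$ be defined like $\varphi_n$, with the three components of $Y_A$ divided by $\cgr\sqrt n$, $\cres\sqrt n$ and $\sigma_n$. Let $\varphi$ be defined from independent samples of $\lambda_\fT$ and from $Y(x,y)=(d_\fT(x,y),d_\fT(x,y),\phi(y)-\phi(x))$.

\begin{proposition}\label{prop:fdd}
For every array $\xi$, we have $\tilde\varphi_n(\xi)\to\varphi(\xi)$.
\end{proposition}

\begin{proof}
Let $\delta(\xi)=\limsup_n|\tilde\varphi_n(\xi)-\varphi(\xi)|\leq2$. Given $\Delta$, let the $I(a)$ be independent with law $\Delta$. The increments of $\phi$ on the three pieces in (A2) are conditionally independent, so
\[
\varphi(\xi)=\E\Bigl[\prod_i\varphi(\Delta_i\circ\xi^{I,i})\Bigr].
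\]
By Lemmas~\ref{lem:rad} and~\ref{lem:rv}, all the moments of the rescaled vectors $Y_A(V_a,V_b)$ are bounded in $n$. In particular the $\tilde\varphi_n$ are uniformly Lipschitz. Realize the convergence $N/n\to\Delta$ almost surely. Then $\sigma_{N_i}/\sigma_n\to\Delta_i^{1/4}$. Lemma~\ref{lem:rec}(2) and Fatou's lemma give
\begin{equation}\label{eq:contract}
\delta(\xi)\leq\E\Bigl[\sum_{i=1}^3\delta(\Delta_i\circ\xi^{I,i})\Bigr].
\end{equation}
We show that $\delta=0$ by induction on $|S|$. The case $|S|=1$ is trivial.

If $|S|=2$, the exponent is the scalar product of $Y(V_1,V_2)$ with a single vector $(\alpha,\alpha',\theta)\in\R\times\R\times\R^d$. Put $\|\xi\|=|\alpha|+|\alpha'|+|\theta|^2$, so that $\|x\circ\xi\|=x^{1/2}\|\xi\|$. By Lemma~\ref{lem:mean}, the means of the two rescaled distances converge to their continuum value $\mathfrak m$. By lattice symmetry and the definition of $\sigma_n$, the rescaled displacement has mean $0$ and covariance $\mathfrak m\,\mathrm{Id}$, as it does in the continuum. Taylor's formula therefore gives $\delta(\xi)\leq M\|\xi\|^{3/2}$ for a finite $M$. Take $M$ minimal. The array $\xi^{I,i}$ equals $\xi$ if $I^{-1}(i)$ is nonempty, and it has one index otherwise. So \eqref{eq:contract} gives
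\[
M\leq3M\,\E\bigl[(2\Delta_1-\Delta_1^2)\Delta_1^{3/4}\bigr]=\tfrac{34}{39}M,
\]
and $M=0$.

Let $|S|=k\geq3$. If $|I^{-1}(i)|\leq k-2$, then $\xi^{I,i}$ has fewer than $k$ indices, and its term in \eqref{eq:contract} vanishes by induction. At most one $i$ has $|I^{-1}(i)|\geq k-1$, and such an $i$ exists with a probability $p_k<1$. Taking suprema over the arrays with $k$ indices gives $\sup\delta\leq p_k\sup\delta$.
\end{proof}

\subsection{Tightness and conclusion}

\begin{lemma}\label{lem:cover}
For every $\epsilon>0$ there are $M<\infty$ and $\delta>0$ such that, for large $n$, the following holds with $\bP_n$-probability at least $1-\epsilon$. The polymer $A$ is the union of $M$ polymers, each of which has at least $\delta n$ edges, graph diameter at most $\epsilon\sqrt n$, and Euclidean diameter at most $\epsilon\sigma_n$.
\end{lemma}

\begin{proof}
Split $A$ using two uniform vertices. Split each piece in the same way, and continue for $l$ rounds. This gives $M=3^l$ pieces, and \eqref{eq:kernel} holds for the sum over these pieces with $\cK^l$ in place of $\cK$.

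Take either of the two distances, with its scale $r_n\asymp\sqrt n$ or $r_n\asymp\sigma_n$, and fix $p\geq p_0$. By \eqref{eq:half}, we have $\cK(r^p)\leq\frac12r^p+C$ everywhere. Also $\cK1\leq C$. Lemma~\ref{lem:rad} then gives
\[
\bE_n\Bigl[\sum_{\text{pieces }A'}\rad(A')^p\Bigr]\leq C2^{-l}r_n^p+C_l.
\]
By Markov's inequality, the bounds on the diameters hold with probability at least $1-\epsilon/2$, if we first fix a large $l$ and then take $n$ large.

The function $g(k)=(k+1)^{-1/4}$ satisfies $\cK g\leq Cg$. So, for large $n$, the mean number of pieces with fewer than $\delta n$ edges is at most $2C^l\delta^{1/4}$. It remains to choose $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Regular variation was proved in Lemma~\ref{lem:rv}. Let $\cX_n^K$ be the restriction of $\cX_n$ to the points $o,V_1,\dots,V_K$, equipped with their empirical measure. Define $\fX^K$ in the same way. The distance $\dG$ between two such spaces is at most the largest difference between the entries of their rescaled arrays $Y$. Hence $\cX_n^K\to\fX^K$ in law, by Proposition~\ref{prop:fdd}, Lemma~\ref{lem:rec}(1) and (A1).

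On the event of Lemma~\ref{lem:cover}, each piece has $m_A$-mass at least $\delta$. So all the pieces contain one of $V_1,\dots,V_K$, except with probability at most $M(1-\delta)^K$. Assign each vertex to one piece that contains it. This partitions the vertices into at most $M$ cells, whose empirical masses approach their $m_A$-masses in probability as $K\to\infty$, uniformly in $A$. Let two points correspond when they lie in a common piece. Since $R_A\leq d_A$, this correspondence shows that
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\bP_n\bigl[\dG(\cX_n,\cX_n^K)>\epsilon\bigr]=0\qquad\text{for all }\epsilon>0.
\]
Also $\fX^K\to\fX$ almost surely, because $\fT$ is compact, $\lambda_\fT$ has full support and $\phi$ is continuous. Therefore $\cX_n\to\fX$ in law.

Finite spaces are dense for $\dG$, so the topology is separable and Skorokhod's representation theorem applies. The assertion on the walk follows from Proposition~\ref{prop:croydon}.
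\end{proof}

\subsection{The spatial scale and the conditioning on height}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
We now assume (TP) as well.

\step{Step 1: The spatial scale.}
The function $F(A)=(|A|+1)^{-1}\sum_{x\in A}\psi_r(x)$ is slow as $r\to\infty$. Use \eqref{eq:deg} to insert the factor $\deg_A(o)/(2\kappa)$, and then exchange the roles of $o$ and $x$. As $n,r\to\infty$, this gives
\begin{equation}\label{eq:bulk}
\sum_x\psi_r(x)G_n(x)=b_n\bE_n[F]=b_n\bigl(\kappa^{-1}\bE_n[\psi_r(V_1)]+o(1)\bigr).
\end{equation}
Splitting with one extra vertex gives $nG_n\leq C\sum_{k+l+m=n}b_m\,G_k*G_l$. Hence
\begin{equation}\label{eq:tail}
\sum_{n>n_1}G_n\leq C\,(G*G)\sum_{m\geq0}\frac{b_m}{\max(m,n_1)}\leq Cn_1^{-1/2}\,G*G.
\end{equation}

Let $r\to\infty$ along integers for which $\sigma_{r^4}^2/r^2$ has a limit $\ell\in[0,\infty]$. Put $\Phi(x)=\E[\exp(-x|\phi(V)|^2/2)]$, where $V$ is a sample from $\lambda_\fT$, and put $\Phi(\infty)=0$. If $n/r^4\to t\in(0,\infty)$, then Theorem~\ref{thm:limit} gives $\bE_n[\psi_r(V_1)]\to\Phi(\ell\sqrt t)$. Sum \eqref{eq:bulk} over $n\leq Kr^4$. By \eqref{eq:tail} and (TP), the larger sizes contribute at most $CK^{-1/2}r^2$. Divide by $r^2$, let $r\to\infty$, and then let $K\to\infty$. We obtain
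\[
c_*=\frac\beta\kappa\int_0^\infty\Phi(\ell\sqrt t)\,\frac{dt}{\sqrt t}.
\]
The right side is infinite if $\ell=0$, vanishes if $\ell=\infty$, and is proportional to $1/\ell$ otherwise. So all subsequential limits equal one number $\sigma^2\in(0,\infty)$. By regular variation, $\sigma_n\sim\sigma n^{1/4}$.

Part (1) of Theorem~\ref{main} follows with $C_1=\sigma$ and $C_2=1/\cres$. Part (3) is Theorem~\ref{thm:count}.

\step{Step 2: Conditioning on the height.}
We have $\bP=G(o)^{-1}\sum_ma_m\bP_m$, and $a_m\sim\beta m^{-3/2}$. By Lemma~\ref{lem:rad}, $\bP_m[H\geq hn]\leq C_h(m/n^2)^2$. So the sizes outside $[\delta n^2,n^2/\delta]$ contribute at most $C_h\sqrt\delta/n$ to $\bP[H\geq hn]$.

Let $B^{(u)}_t=u^{1/4}\BISE_{t/u^{3/2}}$. By Brownian scaling, this is the process built from an excursion of duration $u$, whose maximum is $\sqrt u\max\mathbf e$. If $\cgr^2m/n^2\to u\in(0,\infty)$, then Theorem~\ref{thm:limit} and Step 1 show that, under $\bP_m$,
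\[
\Bigl(\frac{H(A)}n,\ \bigl(n^{-1/2}X^A_{n^3t}\bigr)_{t\geq0}\Bigr)\to\Bigl(\sqrt u\max\mathbf e,\ \bigl(C_3B^{(u)}_{C_4t}\bigr)_{t\geq0}\Bigr)
\]
in annealed law, where $C_3=\sigma\cgr^{-1/2}$ and $C_4=\cgr^3/\cres$. The law of $\max\mathbf e$ has no atoms. Summing over $m$, we see that the conditioned law converges to the mixture of these limits with respect to $u^{-3/2}du$, restricted to $\{\sqrt u\max\mathbf e\geq h\}$ and normalized. By It\^o's description of the excursion measure, this mixture is the one given by an excursion conditioned to reach $h$. This proves part (2).
\end{proof}

\section{Application to lattice trees and lattice animals}\label{s:app}

By Theorem~\ref{thm:power}, Theorem~\ref{main} follows once $(\square)$ and (TP) are checked for the models listed there.

\subsection{The spread-out models}

Hara, van der Hofstad and Slade \cite{HHS} proved that, for trees and for animals with $d>8$ and $L\geq L_0(d)$, we have $G(x)\sim c|x|^{2-d}$ as $|x|\to\infty$, with $c>0$. This implies $(G*G)(x)\leq C(1+|x|)^{4-d}$; see \cite[Proposition 1.7]{HHS}. That bound is square summable for $d>8$, so $(\square)$ holds. Both parts of (TP) follow by comparing the sums with integrals.

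\subsection{The nearest-neighbour models}

For trees with $d\geq16$ and animals with $d\geq17$, Fitzner and van der Hofstad \cite[Corollary 1.3 and Theorem 1.4]{FH} proved, by a computer-assisted argument, that $(\square)$ holds and that $\hat G(k)\sim c|k|^{-2}$ as $k\to0$, with $c>0$. Here $\hat G$ is the limit of the Fourier transforms of the subcritical two-point functions. These functions increase to $G\in\ell^2(\Z^d)$, so $\hat G$ is also the $L^2$ Fourier transform of $G$.

Let $Z$ be a standard Gaussian vector in $\R^d$, and extend $\hat G$ periodically. By Parseval's identity,
\[
\sum_x\psi_r(x)G(x)=\E[\hat G(Z/r)],\qquad\sum_x\psi_r(x)(G*G)(x)=\E[\hat G(Z/r)^2].
\]
Outside a fixed neighbourhood of $0$, the density of $Z/r$ modulo $2\pi\Z^d$ is exponentially small in $r$. That region is negligible, because $\hat G\in L^2$. Since $\E|Z|^{-4}<\infty$, the first expression is asymptotic to $c\,\E[|Z|^{-2}]\,r^2$ and the second is $O(r^4)$. This is (TP), and the proof of Theorem~\ref{main} is complete. \qed

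\end{document}
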